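# Simplices of invariant measures and strictly ergodic models for countable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for every countably infinite group $G$, which Choquet simplices are the sets of invariant measures of free minimal $G$-actions on the Cantor set. If $G$ does not have property (T), every metrizable simplex occurs. If it does, exactly the metrizable Bauer simplices occur. We also prove the Jewett–Krieger theorem for free actions with spectral gap, and hence for Kazhdan groups. We show that it fails for free groups, which answers a question of Seward.

## 1. Introduction

Throughout, $G$ is a countably infinite group. A *$G$-space* is a nonempty compact metrizable space $X$ with an action of $G$ by homeomorphisms, and $M(X)$ is its set of invariant Borel probability measures. A $G$-space is *free* if all stabilizers are trivial, and *strictly ergodic* if it is minimal and uniquely ergodic. When nonempty, $M(X)$ is a metrizable Choquet simplex. We consider two problems.

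**Which simplices occur?** Downarowicz [D1] showed that every metrizable simplex occurs for a minimal subshift over $\mathbb Z$. Cortez and Petite [CP] extended this to residually finite amenable groups, and Cecchi and Cortez [CC] to congruent monotileable amenable groups. For all amenable groups, Frej and Huczek [FH] showed how to realize faces of $M(X)$, and how to pass to minimal models, when $X$ is free and zero-dimensional.

Much less was known for nonamenable groups.

- Glasner and Weiss [GW] proved that property (T) forces $M(X)$ to be Bauer, and that otherwise the full shift has the Poulsen simplex.
- Following Hjorth–Molberg [HM] and Weiss [W1], Elek [E] proved that every $G$ has a free minimal Cantor action with more than one invariant measure.
- For residually finite groups, Cecchi-Bernales, Cortez and Gómez [CCG] constructed uniquely ergodic Toeplitz subshifts, and Toeplitz subshifts with *at least* $r$ ergodic measures.

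**Which ergodic actions have uniquely ergodic models?** By Jewett [J] and Krieger [K], all ergodic $\mathbb Z$-actions do. By work of Rosenthal and Weiss, so do all free ergodic actions of amenable groups; see [W2]. Seward asked whether this holds for free groups [B+, Question 5.4].

### Results

**Theorem A.** Let $K$ be a nonempty metrizable Choquet simplex. There is a free minimal Cantor $G$-space $Y$ with $M(Y)$ affinely homeomorphic to $K$ if and only if $K$ is Bauer or $G$ does not have property (T).

In particular, every countably infinite group has a free strictly ergodic Cantor action. The main new content is the nonamenable case, although the proof covers all groups. We do not claim that $Y$ is a subshift over a finite alphabet.

Let $\mathbf B=([0,1]^G,\beta)$ be the Bernoulli shift with Lebesgue marginals.

**Theorem B.** Let $G$ be nonamenable and let $X$ be any $G$-space with $M(X)\neq\emptyset$. There are a free minimal Cantor $G$-space $Y$ and an affine homeomorphism $\mu\mapsto\mu'$ from $M(X)$ onto $M(Y)$ such that $(Y,\mu')\cong(X,\mu)\times\mathbf B$ for every $\mu$.

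A probability-measure-preserving (p.m.p.) action has *spectral gap* if there are a finite $S\subset G$ and a constant $C$ such that $\operatorname{Var}\xi\le C\sum_{s\in S}\|\xi-\xi\circ s\|_2^2$ for all $\xi\in L^2$.

**Theorem C.**

1. If $G$ is nonamenable, every essentially free p.m.p. action with spectral gap has a free strictly ergodic Cantor model. This includes every essentially free ergodic action of an infinite group with property (T).
2. If $G$ has the free group $\mathbb F_2$ as a quotient, then some essentially free ergodic p.m.p. action of $G$ has no uniquely ergodic model.

### Method

We start from the idea of Downarowicz, Jin, Lusky and Qiao [DJLQ], who treat $G=\mathbb Z$. They multiply $X$ by a parameter space and cut along spheres whose radii depend on the parameter. To each ergodic measure they continuously assign a parameter for which the cuts are null. This embeds the simplex as a face for a zero-dimensional system. The face theorem of [D2] then removes the unwanted measures.

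We replace the selected parameter by an i.i.d. field of radii, which works for every simplex. The face theorem cannot be carried over: by Theorem C(2), it is false for free groups even for one-point faces. Our main tool, Theorem 3, is a substitute that holds for every group under an isoperimetric hypothesis. For groups without (T), a ground-state argument then gives an isoperimetric measure with almost invariant sets, over which any simplex can be built.

The proof of Theorem 3 uses a nonlinear form of the divisible sandpile [LP]. Its hypothesis is suggested by the link between spectral gap and uniqueness of invariant means [R, S]. The generic uniqueness argument in Section 6 is standard in ergodic optimization [Je], and Section 7 is modelled on Toeplitz constructions.

## 2. Preliminaries

We use the following published results.

- **[GW]** If $G$ has (T), every nonempty $M(X)$ is Bauer. If not, the ergodic measures are dense in $M(\{\pm1\}^G)$.
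- **[E, Theorem 2]** There is a free minimal Cantor $G$-space $Z$ such that every essentially free p.m.p. action on a standard probability space is isomorphic to $(Z,\lambda)$ for some $\lambda\in M(Z)$.
- **[LL]** Every metrizable Choquet simplex is the inverse limit of a sequence of finite-dimensional simplices under affine maps.
- **[GH]** Every nonamenable $G$ has a Cantor $G$-space with no invariant probability measure.
- **[KST]** A Borel graph of degree at most $2$ has a proper Borel $3$-colouring.

Shifts act by $(ga)(h)=a(hg)$, so the *name map* $x\mapsto(\varphi(hx))_{h\in G}$ of any function $\varphi$ is equivariant. Enumerate $G\setminus\{e\}=\{g_1,g_2,\dots\}$. Fix increasing finite symmetric sets $F_n$ with $e,g_n\in F_n$.

For a finite set $S\subset G$, a function $\chi$, and a family of functions $u=(u_s)_{s\in S}$, put
$$\nabla_s\chi=\chi-\chi\circ s,\qquad \operatorname{div}u=\sum_{s\in S}(u_s-u_s\circ s^{-1}),\qquad \|\nabla\chi\|_S=\sum_{s\in S}\|\nabla_s\chi\|_1 .$$
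For an invariant measure,
$$\int\chi\operatorname{div}u=\sum_{s\in S}\int u_s\nabla_s\chi. \tag{1}$$

The representation of $G$ on $L^2_0(\beta)$ embeds in a multiple of the regular representation, and so does its tensor product with any unitary representation. Hence, if $G$ is nonamenable, there are $S$ and $C$ such that, for every p.m.p. action $(X,\mu)$ and every $\xi\in L^2(\mu\times\beta)$,
$$\|\xi-\mathbb E(\xi\mid X)\|_2^2\le C\sum_{s\in S}\|\nabla_s\xi\|_2^2. \tag{2}$$

**Lemma 1.** If $f\in C(X)$ and $\int f\,d\mu<0$ for all $\mu\in M(X)$, then $f\le\operatorname{div}u$ for some finite $S$ and some continuous $u$.

*Proof.* The continuous divergences form a linear subspace $\mathcal D$. Suppose $f-\mathcal D$ misses the open cone of strictly negative functions. By Hahn–Banach, some nonzero positive functional is nonnegative on $f-\mathcal D$. It must vanish on $\mathcal D$, so it normalizes to a measure $\mu\in M(X)$ with $\int f\,d\mu\ge0$. This is a contradiction. ∎

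A *realization* of a set $\mathcal F\subset M(X)$ is a $G$-space $X'$ with a continuous equivariant map $\pi:X'\to X$, not necessarily onto, such that:

- $\pi_*$ maps $M(X')$ bijectively onto $\mathcal F$;
- $\pi:(X',\nu)\to(X,\pi_*\nu)$ is an isomorphism for each $\nu\in M(X')$.

In this case $\pi_*$ is an affine homeomorphism onto $\mathcal F$, and $X'$ is free if $X$ is.

**Lemma 2 (cutting).** Suppose $M(X)\ne\emptyset$. Let $C_1,C_2,\dots$ be open sets whose boundaries are null for all $\mu\in M(X)$. There is a realization $\pi:X'\to X$ of $M(X)$ with clopen sets $C_j'$ such that $\pi^{-1}C_j\subset C_j'\subset\pi^{-1}\overline{C_j}$. If $X$ is minimal, so is $X'$. If, for any two distinct points of $X$, some $C_j$ contains one while $\overline{C_j}$ omits the other, then $X'$ is zero-dimensional.

*Proof.* Let $X_0$ be the set of points whose orbits miss all the boundaries. It is conull for all invariant measures. Let $X'$ be the closure of
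$$\{(x,(1_{C_j}(gx))_{j,g}):x\in X_0\},$$
and let $C'_j$ be the set where coordinate $(j,e)$ equals $1$. Each point of $X_0$ has exactly one preimage, so $X'$ is a realization.

If $X$ is minimal, a nonempty closed invariant subset of $X'$ maps onto $X$. It therefore contains the dense set $\pi^{-1}X_0$. Under the last hypothesis, the symbolic coordinates determine the point of $X'$. ∎

In particular, cutting along null spheres gives a zero-dimensional realization of any uniquely ergodic $G$-space. Note also that a free minimal zero-dimensional $G$-space is a Cantor set.

## 3. Removing unwanted measures

**Definition.** A nonempty compact convex set $\mathcal F\subset M(X)$ is *isoperimetric* if the following holds. For each $f\in C(X)$ with $\max_{\mu\in\mathcal F}\int f\,d\mu<0$, there are a finite $S\subset G$ and $L>0$ such that
$$\int_A f\,d\mu\le L\|\nabla1_A\|_S\qquad\text{for all }\mu\in\mathcal F\text{ and all Borel }A. \tag{3}$$
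The norm is taken with respect to $\mu$.

Integrating (3) over level sets gives $\int f\chi\,d\mu\le L\|\nabla\chi\|_S$ for all $0\le\chi\in L^1(\mu)$. Conditional expectation onto a factor commutes with $\nabla_s$ and contracts $L^1$. So the inequality also holds in every p.m.p. extension of $(X,\mu)$.

**Theorem 3.** Every isoperimetric set $\mathcal F\subset M(X)$ has a realization.

*Proof.* Fix $f\in C(X)$ with $\max_{\mathcal F}\int f<0$. Choose $\delta>0$ so that $f+\delta$ has the same property, and take $S,L$ for $f+\delta$. In every extension of every $\mu\in\mathcal F$,
$$\int f\chi\le-\delta\int\chi+L\|\nabla\chi\|_S\qquad(0\le\chi\in L^1). \tag{4}$$

Put $\theta(t)=2L\tanh t$, with $\theta(\pm\infty)=\pm2L$. Consider the $G$-space
$$X\times\big([0,\infty]\times[-2L,2L]^S\big)^G,$$
and let $w$ and $u=(u_s)$ denote its new coordinates at $e$. Let $X_f$ be the set of points along whose entire orbit the following hold:
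$$u_s=\theta(w-w\circ s)\quad\text{unless }w=w\circ s=\infty, \tag{5}$$
$$\min(w,\ \operatorname{div}u-f)=0. \tag{6}$$
Both conditions are closed. Condition (6) says that $f\le\operatorname{div}u$, with equality wherever $w>0$. In particular,
$$\int f\,d\nu\le0\qquad\text{for every invariant probability }\nu\text{ on }X_f. \tag{7}$$

*Every $\mu\in\mathcal F$ lifts to $X_f$.* Let $\Theta(t)=\int_0^t\theta$. For $\varepsilon>0$, minimize
$$\int\Big(\frac\varepsilon2w^2+\sum_{s\in S}\Theta(\nabla_sw)-fw\Big)\,d\mu$$
over $0\le w\in L^2(\mu)$. The functional is convex, continuous and coercive, so it has a minimizer $w$. Set $u_s=\theta(\nabla_sw)$. The first-order conditions give $\varepsilon w+\operatorname{div}u-f\ge0$ a.e., with equality where $w>0$. Thus
$$\min(w,\ \operatorname{div}u-f)=-\varepsilon w\quad\text{a.e.}$$
Multiplying the first-order condition by $w$ and using (1) and (4), we get
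$$\varepsilon\|w\|_2^2\le\sum_{s\in S}\int\big(L|\nabla_sw|-\theta(\nabla_sw)\nabla_sw\big)\,d\mu\le|S|\sup_t\big(L|t|-t\theta(t)\big)<\infty .$$
Hence $\|\varepsilon w\|_2\to0$ as $\varepsilon\to0$.

Let $\nu_\varepsilon$ be the joint law of $x$ and its $(w,u)$-name. Any weak* limit point as $\varepsilon\to0$ is invariant, projects to $\mu$, and satisfies (5) a.e. It also satisfies (6) a.e., since the left side of (6) is continuous and its $L^1(\nu_\varepsilon)$-norm tends to $0$.

*The lift is unique and is carried by a graph.* Take two lifts of $\mu\in\mathcal F$, possibly equal, and let $\rho$ be their relatively independent joining over $X$. This gives two solutions $(w,u)$ and $(w',u')$ of (5) and (6) on one extension of $(X,\mu)$.

Let $A=\{w=\infty\}$. By (5), $u_s\nabla_s1_A=2L|\nabla_s1_A|$. Therefore
$$\int_Af=\int_A\operatorname{div}u=2L\|\nabla1_A\|_S,$$
and (4) forces $\rho(A)=0$. Likewise $w'<\infty$ a.e.

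Now let $D=\{w>w'\}$. On $D$ we have $\operatorname{div}u=f\le\operatorname{div}u'$, so
$$\sum_{s\in S}\int(u_s-u'_s)\nabla_s1_D\,d\rho\le0 .$$
Where $\nabla_s1_D\ne0$, the number $\nabla_sw-\nabla_sw'$ is nonzero and has the same sign as $\nabla_s1_D$. Since $\theta$ is strictly increasing, the integrand is strictly positive there. Thus $\|\nabla1_D\|_S=0$, and
$$0=\int_D\operatorname{div}u=\int_Df\le-\delta\rho(D).$$
So $\rho(D)=0$. By symmetry $w=w'$, and then $u=u'$, almost everywhere.

The joining is therefore diagonal. This means that the two lifts coincide and that their conditional measures over $X$ are point masses.

*Conclusion.* Let $(f_j)$ be dense in $\{f\in C(X):\max_{\mathcal F}\int f<0\}$, and let $X'$ be the fibre product of the spaces $X_{f_j}$ over $X$. Each $\mu\in\mathcal F$ has exactly one lift to $X'$, and this lift is carried by a graph. If $\mu\in M(X)\setminus\mathcal F$, then Hahn–Banach gives $\int f_j\,d\mu>0$ for some $j$. By (7), such a $\mu$ does not lift. ∎

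**Lemma 4.** Let $X,Z$ be $G$-spaces with $M(X)\neq\emptyset$, and let $\lambda\in M(Z)$. Suppose that (2) holds on $L^2(\mu\times\lambda)$, with the same $S$ and $C$, for all $\mu\in M(X)$. Then $\{\mu\times\lambda:\mu\in M(X)\}$ is isoperimetric.

*Proof.* Let $f\in C(X\times Z)$ have negative integral for all these measures, and put $\bar f(x)=\int f(x,z)\,d\lambda(z)$. By Lemma 1 and (1), there are $S',L'$, independent of $\mu$ and of $A\subset X\times Z$, with $\int_A\bar f\le L'\|\nabla1_A\|_{S'}$. With $p=\mathbb E(1_A\mid X)$ we also have
$$\int_A(f-\bar f)=\int f\,(1_A-p)\le\|f\|_\infty\|1_A-p\|_1=2\|f\|_\infty\|1_A-p\|_2^2\le2C\|f\|_\infty\|\nabla1_A\|_S .$$
Adding the two estimates gives (3). ∎

## 4. Minimal models for nonamenable groups

**Proposition 5.** Let $G$ be nonamenable, and let $X$ be a zero-dimensional $G$-space with $M(X)\ne\emptyset$. Suppose there is a continuous equivariant map $\pi$ from $X$ to a free minimal Cantor $G$-space $Z$. Then there are a free minimal Cantor $G$-space $Y$ and an affine homeomorphism $M(X)\to M(Y)$ under which corresponding measures give isomorphic actions.

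*Proof.* **Step 1: adding paths without adding measures.** Let $P$ be a Cantor $G$-space with no invariant probability. Define the $G$-space
$$J=\{(\pi x,\ (1-t)\delta_x+tp):x\in X,\ p\in\operatorname{Prob}(P),\ t\in[0,1]\}\subset Z\times\operatorname{Prob}(X\sqcup P).$$
It is free, and we identify $X$ with its part $t=0$. For any invariant measure on $J$, the barycentre of the second coordinate is invariant, so it gives $P$ mass zero. Hence $M(J)=M(X)$.

Give $\operatorname{Prob}(X\sqcup P)$ a compatible metric bounded by the total variation norm, and give $J$ the maximum metric $d$. Let $J_{\mathbb Q}$ be the set of $(z,m)\in J$ such that $m(C)$ is rational for every clopen $C$. This set is invariant, dense, and contains $X$.

**Claim.** Given $y_0\in J_{\mathbb Q}$, a finite $F\subset G$ and $\varepsilon>0$, there is a continuous map $h:J\to J$ with $h(J_{\mathbb Q})\subset J_{\mathbb Q}$ such that:

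1. $d(h(fy),fh(y))<\varepsilon$ for all $f\in F$ and $y\in J$;
2. $\mu\{y:h(y)\ne y\}<\varepsilon$ for all $\mu\in M(J)$;
3. $h^{-1}(y_0)$ meets every orbit.

To prove this, fix $p_0\in P$ and define continuous maps $H_s:J\to J$ by
$$H_s(z,m)=(z,(1-s)m+s\delta_{p_0})\quad(0\le s\le1),\qquad H_s\equiv H_{2-s}(y_0)\quad(1<s\le2).$$
Then $H_0=\mathrm{id}$ and $H_2\equiv y_0$. The second coordinate of $H_s(y)$ is $2$-Lipschitz in $s$ for the total variation norm, which is $G$-invariant.

We may assume that $F$ is symmetric and contains $e$. Take an integer $R>4/\varepsilon$ and put $E=F^R$. For $g\in E$, put $s(g)=2(1-|g|/R)$, where $|g|$ is the word length with respect to $F$.

Since $Z$ is free, the first coordinate of $y_0$ has a clopen neighbourhood $U$ with two properties. The sets $gU$, $g\in E$, are disjoint and have diameter less than $\varepsilon$. Also, $U$ has more than $|E|/\varepsilon$ pairwise disjoint translates. Let $U^*$ be the part of $J$ over $U$. Define
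$$h(gy)=gH_{s(g)}(y)\qquad(g\in E,\ y\in U^*),$$
and let $h$ be the identity elsewhere.

This map is continuous, preserves $J_{\mathbb Q}$, and has property 2. It has property 3 because every orbit meets $U^*$.

For property 1, note that $h$ fixes both $y$ and $fy$ unless one of them lies in some $gU^*$ with $|g|<R$. In that case $y=g'y'$ with $y'\in U^*$ and $g',fg'\in E$. The points $h(fy)$ and $fh(y)$ then both lie over $fg'U$, and their second coordinates differ by at most $4/R$ in norm. This proves the claim.

**Step 2: a limit of copies of $J$.** Let $\Sigma=([0,1]^{\mathbb N})^G$, and fix compatible metrics on $\Sigma$ and $\operatorname{Prob}(\Sigma)$. Let $(O_n)$ list a countable base of $\Sigma$, each member infinitely often. Let $c:J\to[0,1]^{\mathbb N}$ have as its coordinates the functions $(z,m)\mapsto1_C(z)$ and $(z,m)\mapsto m(C')$, with $C,C'$ clopen, *each listed infinitely often*.

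We construct continuous maps $\varphi_n:J\to[0,1]^{\mathbb N}$ that have rational coordinates on $J_{\mathbb Q}$ and agree with $c$ in all but finitely many coordinates. The name map $\Phi_n:J\to\Sigma$ of $\varphi_n$ is then an embedding. Write $Y_n$ for its image. We also construct open sets $W_n\supset Y_n$. Start with $\varphi_1=c$ and $W_1=\Sigma$.

Given $\varphi_n$ and $W_n$, use compactness to choose a closed neighbourhood $N_n\subset W_n$ of $Y_n$ such that:

- (a) $N_n$ lies within $1/n$ of $Y_n$ and contains no fixed point of $g_n$;
- (b) every invariant probability carried by $N_n$ is within $1/n$ of $M(Y_n)$.

If $O_n$ meets $Y_n$, choose $y_0\in J_{\mathbb Q}$ with $\Phi_n(y_0)\in O_n$, and put $W_{n+1}=\operatorname{int}N_n\cap GO_n$. Otherwise choose any $y_0\in J_{\mathbb Q}$ and put $W_{n+1}=\operatorname{int}N_n$.

Obtain $\varphi_{n+1}$ from $\varphi_n$ by precomposing its first $k$ coordinates with the map $h$ of the claim. Take $k$ and $F$ large, and then $\varepsilon<2^{-n}$ small. By property 1, $\Phi_{n+1}$ is uniformly as close as we wish to $\Phi_n\circ h$. Together with property 3, this ensures $Y_{n+1}\subset W_{n+1}$.

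Let $Y'=\bigcap_nN_n$. This is exactly the set of limits of sequences $y_n\in Y_n$, so it is a $G$-space. It is free by (a). A basic open set $O$ that meets $Y'$ meets $Y_n$ for all large $n$, and therefore $Y'\subset GO$. So $Y'$ is minimal.

**Step 3: the invariant measures.** Let $J_0$ be the set of $y$ such that $\varphi_n(gy)$ is eventually constant in $n$ for each $g$. By property 2 and Borel–Cantelli, this invariant Borel set is conull for all $\mu\in M(J)$. The limit $\Phi=\lim\Phi_n$ maps $J_0$ equivariantly into $Y'$.

For $y\in J_0$, the sequence $\Phi(y)(e)$ differs from $c(y)$ in only finitely many coordinates. Since each coordinate function of $c$ is repeated infinitely often, $\Phi$ is injective. Hence $\Phi_*:M(J)\to M(Y')$ is affine and injective, and it preserves isomorphism types.

By property 2, $(\Phi_n)_*\to\Phi_*$ uniformly on $M(J)$. Thus $\Phi_*$ is continuous. By (b), its compact image is dense in $M(Y')$, so it is onto.

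Finally, all coordinates are rational almost everywhere for every measure in $M(Y')$. Apply Lemma 2 to the sets where a given coordinate is less than a given number in $\mathbb Q+\sqrt2$. The resulting space is the required $Y$. ∎

## 5. Proofs of Theorems B and C

*Proof of Theorem B.* By [E], there is a free minimal Cantor $G$-space $Z$ with a measure $\lambda$ such that $(Z,\lambda)\cong\mathbf B$. By (2), Lemma 4 and Theorem 3, the set $\{\mu\times\lambda:\mu\in M(X)\}$ has a realization $X_1\to X\times Z$.

Suppose $X_n$ is given, with a metric $d$ and a dense sequence $(x_i)$. In the same way, take a realization
$$X_n'\to X_n\times[0,1]^G\quad\text{of}\quad\{\mu\times\beta:\mu\in M(X_n)\}.$$
Consider the balls with variable radius
$$C_{i,r}=\{(x,t):d(x,x_i)<r(1+t(e))\},\qquad r\in\mathbb Q_{>0}.$$
By Fubini's theorem, the set $\{d(x,x_i)=r(1+t(e))\}$ is null for every $\mu\times\beta$. So we may cut $X'_n$ along the preimages of the $C_{i,r}$, using Lemma 2. Call the result $X_{n+1}$.

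If $x\ne x'$ in $X_n$, there are $i,r$ with $d(x,x_i)<r$ and $d(x',x_i)>2r$. Hence points of $X_{n+1}$ with different images in $X_n$ are separated by a clopen set. It follows that $X_\infty=\varprojlim X_n$ is zero-dimensional.

Moreover, $M(X_\infty)=\varprojlim M(X_n)\cong M(X)$. The measure corresponding to $\mu$ gives the action $(X,\mu)\times\mathbf B^{\mathbb N}\cong(X,\mu)\times\mathbf B$. Now apply Proposition 5 to $X_\infty\to Z$. ∎

*Proof of Theorem C(1).* By [E], the action is isomorphic to some $(Z,\lambda)$ with $Z$ a free minimal Cantor $G$-space. Lemma 4, with $X$ a point, shows that $\{\lambda\}$ is isoperimetric. Theorem 3 and Lemma 2 give a zero-dimensional realization of $\{\lambda\}$. Apply Proposition 5. ∎

*Proof of Theorem C(2).* Take disjoint copies $D_1,D_2,\dots$ of the Bernoulli shift of $\mathbb F_2$, giving $D_j$ mass $2^{-j}$. Let $a_0,b_0$ be the two generators acting on their union.

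Let $\tau$ be a measure-preserving involution that, for each $j$, exchanges a subset of $D_j$ with a subset of $D_{j+1}$, both of mass $8^{-j}$. We take all these subsets disjoint and let $\tau$ be the identity elsewhere.

Now let the generators act by $a_0$ and $b_0\tau$. This action is ergodic, since $a_0$-invariant sets are unions of pieces $D_j$ and $b_0\tau$ connects consecutive pieces. Pull the action back to $G$ and multiply it by $\mathbf B$. As $\mathbf B$ is mixing and essentially free, we obtain an essentially free ergodic action. Call its measure $\mu$.

Put $A_j=D_j\times[0,1]^G$ and $\mu_j=\mu(\cdot\mid A_j)$. Each fixed $g\in G$ agrees on $A_j$ with the unperturbed action, the one without $\tau$, outside a set of $\mu$-measure $O(8^{-j})$. This exceptional set has $\mu_j$-measure $O(4^{-j})$.

The unperturbed actions on the spaces $(A_j,\mu_j)$ are all isomorphic. They have spectral gap, by (2) for $G$ and for $\mathbb F_2$. Hence there are $S$ and $C$ such that, for each bounded measurable $f$,
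$$\operatorname{Var}_{\mu_j}f\le C\sum_{s\in S}\int|\nabla_sf|^2\,d\mu_j+o(1)\qquad(j\to\infty). \tag{8}$$

Suppose the action has a uniquely ergodic model $X$, and regard the $\mu_j$ as measures on $X$. Their weak* limit points are invariant, so $\mu_j\to\mu$. By (8),
$$\operatorname{Var}_\mu f\le C\sum_{s\in S}\|\nabla_sf\|_2^2$$
for all continuous $f$, and hence for all $f\in L^2(\mu)$. Taking $f=1_{A_j}$ gives $2^{-j}(1-2^{-j})=O(8^{-j})$, a contradiction. ∎

## 6. A uniquely ergodic system with almost invariant sets

**Proposition 6.** Suppose $G$ does not have (T). There is a free zero-dimensional $G$-space $W$ with a unique invariant measure $\lambda$, of full support, together with continuous functions $\sigma_n:W\to\{\pm1\}$ and clopen sets $B_n$, such that
$$\lambda(B_n)\to0,\qquad\int\sigma_n\,d\lambda\to0,$$
$$\sigma_k(gw)=\sigma_k(w)\quad\text{whenever }w\notin B_n,\ g\in F_n,\ k\ge n. \tag{9}$$

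*Proof.* **Step 1: an energy with a unique minimizer.** Consider configurations that have, at each site $g\in G$ and in each row $n\ge1$, a symbol
$$(\sigma_n,b_n,c_n)\in\{\pm1\}\times\{0,1\}\times\{0,1,2\}.$$
Let $\Omega$ be the set of configurations satisfying two rules:

- the colours $c_n$ at the sites $g$ and $g_ng$ differ;
- if $b_n=0$ at $g$, then $\sigma_k$ is constant on $F_ng$ for every $k\ge n$.

As functions on $\Omega$, the letters $\sigma_n,b_n,c_n$ denote the symbols at $e$. The first rule makes $\Omega$ a free $G$-space. Also $M(\Omega)\ne\emptyset$: take constant $\sigma_n$ and $b_n$, and obtain the colours from [KST] applied to a free p.m.p. action.

Choose $a_n>0$ such that
$$\sum_n2a_n|F_n|^2\le1,\qquad\sum_{k>n}2a_k\le\varepsilon_n:=4^{-n}a_n .$$
By [GW], ergodic measures approximate the average of the point masses at the two fixed points of $\{\pm1\}^G$. So there is an ergodic measure $\rho_n$ for which $\sigma$ is nonconstant on $F_n$ with probability less than $\varepsilon_n$, and $(\int\sigma(e)\,d\rho_n)^2<\varepsilon_n$.

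By ergodicity, the $L^2$-closed convex hull of the translates of $\sigma(e)$ contains its mean. Hence there is a finitely supported probability vector $\alpha_n$ on $G$ with $\int(\sum_g\alpha_n(g)\sigma(g))^2\,d\rho_n<\varepsilon_n$. On $\Omega$, put
$$Q_n(\omega)=\Big(\sum_g\alpha_n(g)\sigma_n(g\omega)\Big)^2 .$$

Let $(\psi_n)$ list the indicators of all clopen subsets of $\Omega$. By inserting zero functions, arrange that $\psi_n$ depends only on the rows up to $n$ at the sites of $F_n$. For $t\in[0,1]^{\mathbb N}$, define
$$U=\sum_nU_n,\qquad U_n=a_n\big(b_n+2^{-n}Q_n+4^{-n}t_n\psi_n\big)\in[0,2a_n].$$

The function $\mathcal E(t)=\min_{\nu\in M(\Omega)}\int U\,d\nu$ is continuous and concave. By Fubini's theorem, all its partial derivatives exist at Lebesgue-almost every $t$. Fix such a $t\in(0,1)^{\mathbb N}$. Every minimizer $\nu$ satisfies $4^{-n}a_n\int\psi_n\,d\nu=\partial_n\mathcal E(t)$ for all $n$. So there is a unique minimizer $\mu$. Write $\mathcal E=\int U\,d\mu$.

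**Step 2: two comparisons.** First, modify a $\mu$-random configuration by setting $\sigma_k\equiv1$ and $b_k\equiv0$ for all $k\ge n$. The result lies in $\Omega$, and $U_m$ is unchanged for $m<n$. Since $\mu$ is a minimizer,
$$0\le-a_n\int b_n\,d\mu+2^{-n}a_n+2\varepsilon_n .$$
Thus $\int b_n\,d\mu\le3\cdot2^{-n}$.

Second, replace the signs $\sigma_n$ by an independent sample from $\rho_n$. At each site $g$ where this sample is nonconstant on $F_ng$, set $b_m=1$ for all $m\le n$. The result again lies in $\Omega$. The expected energy changes as follows.

- The terms with $m<n$ increase by at most $\sum_m2a_m|F_m|\varepsilon_n\le\varepsilon_n$ in total.
- The terms with $m>n$ increase by at most $\varepsilon_n$ in total.
- The $n$th term increases by at most $a_n\varepsilon_n+2^{-n}a_n(\varepsilon_n-\int Q_n\,d\mu)+\varepsilon_n$.

Hence $2^{-n}a_n\int Q_n\,d\mu\le5\varepsilon_n$, and so
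$$\Big(\int\sigma_n\,d\mu\Big)^2\le\int Q_n\,d\mu\le5\cdot2^{-n}.$$

**Step 3: $\{\mu\}$ is isoperimetric.** Let $A\subset\Omega$ be Borel, and let $\omega,\omega'$ be independent with law $\mu$. Form a configuration by copying site $g$ from $\omega'$ if $g\omega\in A$, and from $\omega$ otherwise.

Call a site $g$ *$n$-mixed* if $h\mapsto1_A(h\omega)$ is nonconstant on $F_ng$. At each $n$-mixed site, set $b_n=1$ and erase $c_n$. Recolour these sites in three rounds, according to their $c_n$-colours in $\omega$. A site $g$ receives the least colour not currently present at $g_n^{\pm1}g$. Sites treated in the same round are not adjacent, so the new colouring is proper.

The resulting configuration $\omega''$ lies in $\Omega$ and has an invariant law. Therefore $\mathbb E\,U(\omega'')\ge\mathcal E$.

Let $\omega^*=\omega'$ if $\omega\in A$, and $\omega^*=\omega$ otherwise. By independence,
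$$\mathbb E\,U(\omega^*)=\mathcal E-\int_A(U-\mathcal E)\,d\mu .$$
The functions $b_n$ and $\psi_n$ take the same values at $\omega''$ and $\omega^*$ unless $\nabla_g1_A(\omega)\ne0$ for some $g\in F_n^2$. Also,
$$|Q_n(\omega'')-Q_n(\omega^*)|\le4\sum_g\alpha_n(g)|\nabla_g1_A(\omega)| .$$
It follows that
$$\int_A(U-\mathcal E)\,d\mu\le\sum_g\gamma_g\|\nabla_g1_A\|_1,\qquad\gamma_g=\sum_n\big(2a_n1_{F_n^2}(g)+4a_n\alpha_n(g)\big), \tag{10}$$
and $\sum_g\gamma_g<\infty$.

Now let $f\in C(\Omega)$ satisfy $\int f\,d\mu<0$, and choose $\delta>0$ with $\int(f+\delta)\,d\mu<0$. The set of $\nu\in M(\Omega)$ with $\int(f+\delta)\,d\nu\ge0$ is compact and omits the unique minimizer. So for large $N$, the function $f+\delta-N(U-\mathcal E)$ has negative integral for every $\nu\in M(\Omega)$. By Lemma 1, (1) and (10), there are $S$ and $L$, independent of $A$, such that
$$\int_Af\,d\mu\le-\delta\mu(A)+L\|\nabla1_A\|_S+N\sum_g\gamma_g\|\nabla_g1_A\|_1 .$$
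Choose a finite $S'$ with $2N\sum_{g\notin S'}\gamma_g\le\delta$. Since $\|\nabla_g1_A\|_1\le2\mu(A)$, the terms with $g\notin S'$ are absorbed by $-\delta\mu(A)$. This proves (3).

By Theorem 3 and Lemma 2, $\{\mu\}$ has a zero-dimensional realization. Let $W$ be the support of its invariant measure. Pull back the functions $\sigma_n$ and the sets $B_n=\{b_n=1\}$ to $W$. ∎

## 7. Building an arbitrary simplex

**Proposition 7.** Let $W$ be as in Proposition 6, and let $K$ be a nonempty metrizable Choquet simplex. There is a zero-dimensional $G$-space $X$, with a continuous equivariant map to $W$, such that $M(X)\cong K$. If $W$ is minimal, $X$ can be chosen minimal.

*Proof.* By [LL], write $K=\varprojlim(\operatorname{Prob}(V_n),p_n)$, where the sets $V_n$ are finite and the maps $p_n:\operatorname{Prob}(V_{n+1})\to\operatorname{Prob}(V_n)$ are affine. We use $\ell^1$-norms and the associated operator norms, so each $p_n$ is a contraction. Let $T_n$ be the set of maps $V_{n+1}\to V_n$, viewed as stochastic $0$–$1$ matrices. Then $p_n$ lies in the convex hull of $T_n$. Sets and functions on $W$ are pulled back to extensions without comment.

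**Construction.** We inductively choose a finite clopen partition $\mathcal P_n$ of $W$, an integer $r_n$, and a continuous map $\xi_n:W\to T_n$.

*(i)* Choose $\mathcal P_n$ with mesh less than $1/n$, so that $\xi_j\circ g$ is constant on its atoms for all $j<n$ and $g\in F_n$.

*(ii)* Choose $r_n\ge n$, larger than all previous $r_j$, with the following property.

> $(*)$ Let $x$ be a $V_n$-valued function on a p.m.p. extension of $(W,\lambda)$, such that $x\circ g=x$ off $B_{r_n}$ for all $g\in F_{r_n}$. Then the joint law of $x$ and the $\mathcal P_n$-atom is within $2^{-n}$ of the product of its marginals.

To see that this is possible, apply Lemma 1 to the functions $\pm(1_C-\lambda(C))-\eta$, for $C\in\mathcal P_n$ and a small $\eta>0$. We obtain $S$ and $L$ such that, for every set $A$ in every extension $\nu$,
$$|\nu(A\cap C)-\nu(A)\lambda(C)|\le\eta+L\|\nabla1_A\|_S .$$
If $A$ is a level set of $x$ and $S\subset F_{r_n}$, the last term is at most $L|S|\lambda(B_{r_n})$. So $(*)$ holds for large $r_n$.

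*(iii)* Choose $\xi_n$, a function of finitely many $\sigma_k$ with $k\ge r_n$, such that $\|\int\xi_n\,d\lambda-p_n\|\le2^{-n}$ and the following holds.

> $(**)$ For every $C\in\mathcal P_n$ and $\tau\in T_n$, some $w\in C$ has $\xi_n(gw)=\tau$ for all $g\in F_n$.

To do this, take $l$ and a surjection $\zeta:\{\pm1\}^l\to T_n$ whose average is within $2^{-n-1}$ of $p_n$. By (9), every weak $L^2$-limit point of $(\sigma_k)$ is invariant. It is therefore constant, and the constant is zero. Thus $\sigma_k\to0$ weakly.

We can therefore choose $r_n\le k_1<\dots<k_l$ successively so that $(\sigma_{k_1},\dots,\sigma_{k_l})$ is as close as we wish to uniformly distributed on each $C\in\mathcal P_n$. Since $\lambda$ has full support, we may also require $\lambda(B_{k_1})<2^{-l-1}\min_C\lambda(C)$. Put $\xi_n=\zeta(\sigma_{k_1},\dots,\sigma_{k_l})$. Each set $C\cap\{\xi_n=\tau\}$ then contains a point outside $B_{k_1}$, which gives $(**)$.

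Let $x_n$ denote the $V_n$-coordinate at $e$ on $W\times(\prod_nV_n)^G$. Define $X$ by requiring, at every point $y$ of the orbit and for every $n$,
$$x_n(y)=\xi_n(y)\,x_{n+1}(y), \tag{11}$$
$$x_n(gy)=x_n(y)\quad\text{if }y\notin B_{r_n}\text{ and }g\in F_{r_n}. \tag{12}$$
These conditions are closed. They imply
$$x_j(gy)=\xi_j(gy)\cdots\xi_{n-1}(gy)\,x_n(y)\qquad(y\notin B_{r_n},\ g\in F_n,\ j\le n). \tag{13}$$

**The map to $K$.** Each $\nu\in M(X)$ projects to $\lambda$. Let $m_n(\nu)$ be the law of $x_n$. By (11), (iii) and $(*)$ at level $n+1$, we have $\|m_n-p_nm_{n+1}\|\le2^{1-n}$. Hence
$$\|m_n-p_n\cdots p_{k-1}m_k\|\le2^{2-n}\qquad(k\ge n). \tag{14}$$
So the limits $\kappa_n(\nu)=\lim_kp_n\cdots p_{k-1}m_k(\nu)$ exist uniformly in $\nu$. They define a continuous affine map $\kappa:M(X)\to K$, and $\|\kappa_n-m_n\|\le2^{2-n}$.

**Injectivity.** Let $f$ be a locally constant function on $X$. By (13) and (i), for large $n$ it agrees off $B_{r_n}$ with a function $f_n$ of the $\mathcal P_n$-atom and $x_n$, where $|f_n|\le\|f\|_\infty$. By $(*)$,
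$$\int f\,d\nu=\lim_n\int f_n\,d(\lambda\times\kappa_n(\nu)).$$
Thus $\kappa(\nu)$ determines $\nu$.

**Surjectivity.** Let $(q_n)\in K$ and fix $k$. Take independent $w\sim\lambda$ and $v\sim q_k$. Set $x_k=v$ at all sites, define the rows $n<k$ by (11), and make the rows $n>k$ constant. The resulting law $\nu_k$ is invariant. It satisfies (11) for $n<k$. By (9), it satisfies (12) for all $n$, since $\xi_j$ depends only on signs $\sigma_i$ with $i\ge r_j$.

The proof of (14) therefore gives $\|m_n(\nu_k)-q_n\|\le2^{2-n}$ for $n\le k$. Any limit point $\nu$ of $(\nu_k)$ is carried by $X$ and satisfies $\|m_n(\nu)-q_n\|\le2^{2-n}$ for all $n$. Hence $\kappa(\nu)=(q_n)$. So $\kappa$ is an affine homeomorphism.

**Minimality.** Suppose $W$ is minimal, and let $Y\subset X$ be a minimal subset. It projects onto $W$.

Let $y\in X$ lie outside $B_{r_n}$ for infinitely many $n$. This holds almost everywhere for every $\nu\in M(X)$. For each such $n$, $(**)$ gives a point $w_n$ in the $\mathcal P_n$-atom of $y$ such that $\xi_n(gw_n)$ is the constant map with value $x_n(y)$ for all $g\in F_n$. Choose $y_n\in Y$ over $w_n$.

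By (11), (13) and (i), we have $x_j(gy_n)=x_j(gy)$ for $j\le n$ and $g\in F_n$. So $y_n\to y$, and $y\in Y$. Hence $M(Y)=M(X)$, and we replace $X$ by $Y$. ∎

*Proof of Theorem A.* Necessity is [GW]. We prove sufficiency.

Suppose $G$ has (T) and $K$ is Bauer. Then $G$ is nonamenable, and $K\cong M(X)$, where $X$ is the compact set of extreme points of $K$ with the trivial action. Apply Theorem B.

Suppose $G$ does not have (T). Propositions 6 and 7 give a free zero-dimensional $X$ with $M(X)\cong K$. If $G$ is nonamenable, apply Theorem B. If $G$ is amenable, every nonempty closed invariant subset of $W$ carries an invariant measure, which must be $\lambda$. Since $\lambda$ has full support, $W$ is minimal. Proposition 7 then lets us take $X$ minimal. ∎
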